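\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}{Convention}
\newenvironment{subproof}{\begin{proof}\renewcommand{\qedsymbol}{$\triangleleft$}}{\end{proof}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sum}{\mathbf S}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Continued fractions and $\times b$-invariant measures]{Continued fractions and $\times b$-invariant measures: the law of the iterated logarithm}
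\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an ergodic measure of positive entropy for multiplication by an integer $b\geq2$ modulo one. We prove that the continued fraction of $\mu$-almost every point obeys the law of the iterated logarithm, both for the denominators of the convergents and for the frequency of each pattern, with exactly the constants that hold for Lebesgue measure. No mixing assumption is made on $\mu$. We deduce this from Strassen's functional law for the corresponding geodesics on the modular surface.

The proof rests on the fact that a stationary process carries only a summable amount of information between distant digits. Using multislicing and the spectral gap of Hecke operators, we show that any bias in the continued fraction must be paid for out of this finite amount.
\end{abstract}
\maketitle

\section{Introduction}

One expects that a constraint on one expansion of a real number leaves no trace in an unrelated expansion. In this paper we ask how precisely this holds for the base $b$ expansion and the continued fraction.

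Let $\xi=[0;a_1,a_2,\ldots]$ be irrational, with convergents $p_k/q_k$. For a finite string $w$ of positive integers, let $C_w(k)$ be the number of occurrences of $w$ in $a_1\cdots a_k$, and let $\mathfrak g(w)$ be the Gauss measure of the cylinder of $w$. By a \emph{discrepancy} we mean one of the sequences
\[
D_k=\log q_k-\frac{\pi^2}{12\log 2}\,k,\qquad D_k=C_w(k)-\mathfrak g(w)\,k .
\]
Put $\varphi(k)=\sqrt{2k\log\log k}$. It is classical \cite{PS,IK} that for each discrepancy there is a constant $\sigma_D$ such that Lebesgue almost every $\xi$ satisfies
\begin{equation}\label{LIL}
\limsup_{k\to\infty}\frac{D_k}{\varphi(k)}=\sigma_D,\qquad \liminf_{k\to\infty}\frac{D_k}{\varphi(k)}=-\sigma_D .
\end{equation}

Now fix an integer $b\geq2$, and let $\mu$ be a $\times b$-invariant ergodic probability measure on $[0,1)$ of positive entropy. Host \cite{Host} proved that $\mu$-typical points are normal in bases coprime to $b$. Hochman and Shmerkin \cite{HS} obtained normality in integer bases for a class of Gauss-invariant measures, leaving open the opposite direction, from $\times b$ to continued fractions. In that direction, Einsiedler, Fishman and Shapira \cite{EFS} showed that every pattern occurs in the continued fraction of a $\mu$-typical point, and Shi \cite{Shi} proved an averaged equidistribution statement up to escape of mass. By the work of Das, Fishman, Simmons and Urba\'nski \cite{DFSU}, $\mu$-typical points are not very well approximable. These results give no bound on the discrepancies. We determine their exact size.

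\begin{theorem}[Proven in Section \ref{secCF}]\label{thmCF}
Let $\mu$ be a $\times b$-invariant ergodic probability measure of positive entropy. Then $\mu$-almost every $\xi$ satisfies \eqref{LIL} for every discrepancy $D$, with the same constant $\sigma_D$ as for Lebesgue measure.
\end{theorem}

Thus typical points have normal continued fractions and obey L\'evy's theorem, with the optimal rate. By contrast, the frequencies of their base $b$ digits may converge arbitrarily slowly. The entropy hypothesis cannot be dropped, since a generic invariant measure is carried by the Liouville numbers \cite[Theorem 1.13]{DFSU2}.

\medskip
\noindent{\bf Notation.}

\begin{convention}
Constants implied by $\ll$ and $O(\cdot)$ may depend on $b$, on the entropy of $\mu$ and on the test function. They do not depend on the parameter $\beta$ of \S\ref{subwindow}. The meaning of ``large'' may depend on $\beta$ and, in almost sure statements, on the point. Proofs of claims end with $\triangleleft$.
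\end{convention}

\begin{convention}
Words are over $\Sigma=\{0,\ldots,b-1\}$. A word $w$ has length $|w|$ and value $0.w\in[0,1)$. We write $x_{(i,j]}=x_{i+1}\cdots x_j$. The sets of words beginning and ending with $w$ are $w*$ and $*w$. The total mass of a measure $\nu$ is $|\nu|$.
\end{convention}

\begin{convention}
Let $G=\SL_2(\R)$, and let $X=G/\SL_2(\Z)$ be the space of unimodular lattices. The set $X_\tau$ consists of the lattices with no nonzero vector shorter than $\tau$. On $X$ and on its congruence covers $G/\Gamma(q)$, the symbols $\int$ and $\vol$ refer to the invariant probability measure. The open $r$-ball about the identity, for a right-invariant Riemannian metric on $G$, is $B_r$. Finally,
\[
a(t)=\begin{pmatrix}b^{t/2}&0\\0&b^{-t/2}\end{pmatrix},\quad
u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\quad
\Lambda_t=a(t)u(\xi)\Z^2,\quad g_w=a(|w|)u(0.w).
\]
Note that $g_{vw}=g_wg_v$. As $w$ ranges over $\Sigma^k$, the lattices $b^{k/2}g_w\Z^2$ are distinct sublattices of $\Z^2$, each with cyclic quotient of order $b^k$.
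\end{convention}

\subsection{The geodesic flow}
For $f:X\to\R$ put $\osc_rf(z)=\sup_{B_rz}f-\inf_{B_rz}f$.

\begin{definition}
A bounded Borel function $f$ is \emph{regular} if $\int\osc_rf\ll r^\alpha$ for some $\alpha>0$.
\end{definition}

Bounded Lipschitz functions are regular. By Selberg's theorem \cite{Selberg} and \cite{CHH}, every $C^1$ function $\phi$ of mean zero on $G/\Gamma(q)$ satisfies
\begin{equation}\label{decay}
|\langle\phi\circ g,\phi\rangle|\ll\|g\|^{-1/4}\|\phi\|_{C^1}^2\qquad(g\in G),
\end{equation}
uniformly in $q$. After smoothing, this shows that the covariances $c_f(k)$ of a regular function $f$ with $f\circ a(k)$ decay exponentially. Put
\[
\sigma(f)^2=\sum_{k\in\Z}c_f(k),\qquad \Sum_nf=\sum_{t=1}^n\Big(f(\Lambda_t)-\int f\Big),
\]
and interpolate $\Sum_nf$ linearly in $n$. Let $\mathcal K$ be Strassen's set, consisting of the absolutely continuous functions $\phi$ on $[0,1]$ with $\phi(0)=0$ and $\int_0^1|\phi'|^2\leq1$.

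\begin{theorem}[Proven in Section \ref{secproof}]\label{thmflow}
Let $\mu$ be as in Theorem \ref{thmCF} and let $f$ be regular. For $\mu$-almost every $\xi$, the functions $s\mapsto\Sum_{ns}f/\varphi(n)$ form a relatively compact sequence in $C[0,1]$ whose set of limit points is $\sigma(f)\mathcal K$. Moreover, $\Lambda_t\in X_{1/t}$ for all large integers $t$.
\end{theorem}

\subsection{Random walks vs. stationary digits}
When the digits are independent or Markov, $\Lambda_t$ shadows a random walk. Continued fraction normality was proved in these cases by Simmons and Weiss \cite{SW} and by Prohaska and Sert \cite{PrS}. B\'enard, He and Zhang \cite{BHZ} made the equidistribution effective for self-similar measures, and Shao \cite{Shao} extended their result to smooth images of such measures. For a general $\mu$ there is no random walk. The digits near position $t$ may depend on all earlier digits, and hence on $\Lambda_t$ itself, and there may be long stretches without any randomness.

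Our argument has three parts.
\begin{itemize}
\item If the first and last blocks of a long word $w$ are independent, then $g_w\Z^2$ equidistributes exponentially fast. Here we follow the dimension bootstrap of \cite{BFLM,BH,BHZ}, and we use the multislicing theorem of B\'enard and He \cite{BH}. As in the quasi-decay condition of \cite{DFSU}, non-concentration is required only between polynomially separated scales, and only on a set provided by Egorov's theorem.
\item The cost of treating the two blocks as independent is a conditional mutual information. By stationarity it can be shared among many shifts of $\xi$, whose lattices form an expanding chain of Hecke neighbours. The cost per shift is summable by the chain rule. This pairing of the chain rule with a concentration inequality resembles Tao's entropy decrement argument \cite{Tao}.
\item We apply the resulting inequality on three scales. The largest disposes of the stretches without randomness, the smallest gives a martingale approximation in the manner of Gordin \cite{Gordin}, and the middle one identifies its variance.
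\end{itemize}

\noindent{\bf Outline of the paper.}
Section \ref{secCF} derives Theorem \ref{thmCF} from Theorem \ref{thmflow}. Sections \ref{secblocks}, \ref{secstationary} and \ref{secproof} carry out the three parts above, in order.

\section{Proof of Theorem \ref{thmCF} (geodesic flow $\Rightarrow$ continued fractions)}\label{secCF}

\begin{proof}[Proof of Theorem \ref{thmCF} assuming Theorem \ref{thmflow}]
Call a vector $v=(v_1,v_2)$ of a lattice \emph{minimal} if $v_2>0$ and the rectangle $[-|v_1|,|v_1|]\times[-v_2,v_2]$ contains no lattice vectors besides $0$ and $\pm v$. Order the minimal vectors by their second coordinates. Say that $v$ is \emph{followed by} $w=w_1\cdots w_s$ if there are consecutive minimal vectors $v^{-1},v^0=v,v^1,\ldots,v^s$ with $v^j=w_jv^{j-1}+v^{j-2}$ for $1\leq j\leq s$. These notions are invariant under $a(t)$. By Lagrange's theorem on best approximations, the minimal vectors of $u(\xi)\Z^2$ are, with $O(1)$ exceptions, the vectors $(q_k\xi-p_k,q_k)$. The $k$th is followed by $a_{k+1}\cdots a_{k+s}$.

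Let $f_0$ count the minimal vectors with $1\leq v_2<b^{1/2}$, and let $f_w$ count those among them that are followed by $w$. If the first coordinates of two minimal vectors have the same sign, then their second coordinates differ by a factor of at least $2$, as one sees by subtracting them. So $f_0$ and $f_w$ are bounded.

By Minkowski's theorem, these functions are determined by inequalities between coordinates of lattice vectors in a ball whose radius depends only on $w$ and $b$. An element of $B_r$ can therefore change their values only if some nonzero vector in a fixed ball has a coordinate within $O(r)$ of $0$, $\pm1$ or $\pm b^{1/2}$. By Siegel's mean value formula this event has volume $O(r)$. Thus $f_0$ and $f_w$ are regular.

Let $I_0=\int f_0>0$, $I_w=\int f_w$ and $n_k=\lfloor2\log_bq_k\rfloor$. The $k$th convergent is counted by $f_0(\Lambda_t)$ exactly when $t=n_k$. Hence
\[
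\Sum_{n_k}f_0=k-\frac{2I_0}{\log b}\log q_k+O(1),\qquad
\Sum_{n_k}\Big(f_w-\frac{I_w}{I_0}f_0\Big)=C_w(k)-\frac{I_w}{I_0}k+O(1).
\]
In particular $k\sim I_0n_k$ almost surely. When $b^t$ is comparable to $q_kq_{k+1}$, the lattice $\Lambda_t$ has a vector of length $O((q_k/q_{k+1})^{1/2})$. The last assertion of Theorem \ref{thmflow} thus gives $n_{k+1}-n_k\ll\log n_{k+1}$. So the upper and lower limits $\pm\sigma(f)$ of $\Sum_nf/\varphi(n)$ are attained along $(n_k)$.

This proves \eqref{LIL} with centring constants and limits that do not depend on $\mu$. Lebesgue measure is one admissible choice of $\mu$, so they are the classical ones.
\end{proof}

\section{Equidistribution for two independent blocks of digits}\label{secblocks}

In this section a word $SME$ consists of a random start $S$, an arbitrary fixed middle $M$, and a random end $E$ independent of $S$.

\begin{proposition}\label{propblocks}
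For every $0<\kappa\leq1/4$ there are $\eta,c>0$ such that the following holds for large $R$. Let $M$ be a word, let $P_0,Q_0$ be probability measures on $\Sigma^R$, and let $P\leq P_0$ and $Q\leq Q_0$ be measures. Suppose that for all $S$ in the support of $P$ and all $E$ in the support of $Q$:
\begin{itemize}
\item[(i)] $P_0(S)\leq b^{-\kappa|S'|}P_0(*S'')$ whenever $S=S'S''$ and $|S'|\geq\eta R$;
\item[(ii)] $g_{SM}\Z^2\in X_{b^{-\eta R}}$;
\item[(iii)] $Q_0(E'E''*)\leq b^{-\kappa|E''|}Q_0(E'*)$ whenever $E'E''$ is a prefix of $E$ and $|E''|\geq\eta R$.
\end{itemize}
Let $r=b^{-cR}$ and $m\leq cR$. Then every bounded Borel function $F\geq0$ on $G/\Gamma(b^m)$ satisfies
\[
\sum_{S,E}P(S)Q(E)\inf_{B_rg_{SME}\Gamma(b^m)}F\ \leq\ |P||Q|\int F+b^{-cR}\sup F.
\]
\end{proposition}

\subsection{Gaining dimension}
For $\theta\in\SO(2)$ and $v\in\R^3$ put
\[
\psi_\theta(v)=\theta\,u(v_1)\operatorname{diag}(e^{v_2},e^{-v_2})\,u(v_3)^{\mathsf T}.
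\]

\begin{theorem}[{\cite[Theorem 1.6]{BH}}]\label{thmBH}
For every $\kappa_1>0$ there is $\epsilon_1>0$ such that the following holds for small $\rho$. Let $\zeta$ be a probability measure on $\SO(2)$, let $\nu$ be a measure on $B_1$, and let $s\in[\kappa_1,1-\kappa_1]$. Suppose that balls of radius $r\in[\rho,\rho^{\epsilon_1}]$ have $\zeta$-mass at most $r^{\kappa_1}$ and $\nu$-mass at most $r^{3s}$. Then for all $\theta$ outside a set of $\zeta$-mass at most $\rho^{\epsilon_1}$, there is a set $A_\theta$ with $\nu(G\setminus A_\theta)\leq\rho^{\epsilon_1}$ and
\[
\nu\big(A_\theta\cap\psi_\theta(v+\mathcal R)\big)\leq\rho^{3(s+\epsilon_1)/2}\qquad(\|v\|<1),
\]
where $\mathcal R=[0,1]\times[0,\rho^{1/2}]\times[0,\rho]$.
\end{theorem}

We need the following form of it on $X$, a version of the dimension increment in \cite{BHZ}.

\begin{lemma}\label{lemgain}
For every $\kappa'>0$ there is $0<\epsilon<\kappa'$ such that the following holds for large $\ell$. Let $\rho=b^{-2\ell}$ and $s\in[\kappa',1-\kappa']$. Let $\nu$ and $\zeta$ be finitely supported measures of mass at most $1$ on $X_{\rho^\epsilon}$ and $[0,1]$. Suppose that for $r\in[\rho,\rho^\epsilon]$, balls of radius $r$ have $\nu$-mass at most $r^{3s}$ and intervals of length $r$ have $\zeta$-mass at most $r^{\kappa'}$. Then there are sets $Z_y\subset X$ with $\int\nu(Z_y)\,d\zeta(y)\leq\rho^\epsilon$ such that for all $y$ and $z'$,
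\[
\nu\{z\notin Z_y:a(\ell)u(y)z\in B_{b^{-\ell}}z'\}\leq b^{-3(s+\epsilon)\ell}.
\]
\end{lemma}

\begin{proof}
Take $\epsilon_1\leq\kappa'$ from Theorem \ref{thmBH} with $\kappa_1=\kappa'/2$, and let $\epsilon$ be a small multiple of $\epsilon_1$. Let $\theta_y$ rotate $(1,0)$ to the direction of $(-y,1)$. The map $y\mapsto\theta_y$ is bi-Lipschitz. The upper left entry of $u(y)\theta_y$ vanishes, so $a(\ell)u(y)\theta_ya(\ell)$ is bounded. The set to be measured therefore lies in a set $\theta_y\mathcal Dz''$, where $\mathcal D=a(\ell)B_{Cb^{-\ell}}a(-\ell)$ for a constant $C$. Elements of $\mathcal D\mathcal D^{-1}$ have the form
\begin{equation}\label{shape}
\begin{pmatrix}1+O(\rho^{1/2})&O(1)\\O(\rho)&1+O(\rho^{1/2})\end{pmatrix}.
\end{equation}

Fix a small neighbourhood $\mathcal U$ of the identity. After cutting $[0,1]$ into $O(1)$ intervals and rotating $\nu$, we may assume that $\theta_y\in\mathcal U$. Lift $\nu$ to the set $\{\|g\|\ll\rho^{-\epsilon}\}$ in $G$, cut the lift into $\rho^{-O(\epsilon)}$ pieces, and move each piece into $\mathcal U$ by a right translation. Two lifts of $z''$ of norm $O(\rho^{-\epsilon})$ differ by an integer matrix of norm $O(\rho^{-2\epsilon})$. Hence on each piece, $\theta_y\mathcal Dz''$ corresponds to at most $\rho^{-O(\epsilon)}$ sets $\mathcal U\cap\theta_y\mathcal Dg$. The bottom row of $\theta^{-1}\psi_\theta(v)$ is $e^{-v_2}(v_3,1)$. So by \eqref{shape}, each of these sets is covered by $O(1)$ sets $\psi_{\theta_y}(v+\mathcal R)$ with $\|v\|<1$.

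Complete the image of $\zeta$ to a probability measure by adding a multiple of Haar measure on $\SO(2)$. Apply Theorem \ref{thmBH} to each piece with the exponent $s-\epsilon_1/2$, which absorbs constant factors. For exceptional $y$ discard the whole piece. The discarded mass is on average at most $\rho^{\epsilon_1-O(\epsilon)}$, and what remains of our set has mass at most $\rho^{3(s+\epsilon_1/2)/2-O(\epsilon)}$.
\end{proof}

\subsection{Proof of Proposition \ref{propblocks}}
Let $\kappa'=\kappa/100$, take $\epsilon$ from Lemma \ref{lemgain}, and let $J=\lceil2/\epsilon\rceil$. Choose $\eta$ with $20\eta\epsilon^{-J}\leq2^{-J-2}$, and put $\tau=b^{-\eta R}$. Call a set of pairs $(S,E)$ \emph{negligible} if its $P\times Q$-mass is at most $b^{-c'R}$, with $c'>0$ depending only on $\kappa$. Write $z(S,E')=g_{SME'}\Z^2$.

\begin{claim}\label{claimcusp}
Outside a negligible set, $z(S,E')\in X_{\tau^4}$ for every prefix $E'$ of $E$.
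\end{claim}

\begin{subproof}
Suppose that after $t$ letters of $E$ some primitive vector is shorter than $\tau^4$. Follow this vector backwards. By (ii) there is a last time $t_1<t$ at which its length is at least $\tau$. Call it $v$ at that time. Then $\|v\|\ll\tau$, so $\pm v$ are the only primitive vectors shorter than $1$. They are thus determined by $S$ and the first $t_1$ letters of $E$.

Let $y$ be the value of the next $k=t-t_1$ letters. From $\|a(k)u(y)v\|<\tau^4$ we get $|v_1+yv_2|<\tau^4$, then $|v_2|\geq\tau/3$, and then $k\geq2\eta R$. So $y$ lies in a prescribed interval of length $6\tau^3$, which leaves at most two choices for its first $\lceil\eta R\rceil$ digits. Using (iii) and summing over $t_1$, we find that the total mass is at most $2R\tau^\kappa$.
\end{subproof}

Say that $(t,\ell)$ has \emph{exponent $s$} if there is $\TT\subset\Sigma^R\times\Sigma^t$ with the following properties. The pairs with $(S,E_{(0,t]})\notin\TT$ are negligible, $z(S,E')\in X_{\tau^4}$ on $\TT$, and for all $E'\in\Sigma^t$ and $z'\in X$,
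\[
P\{S:(S,E')\in\TT,\ z(S,E')\in B_{b^{-\ell}}z'\}\leq b^{-3s\ell}.
\]

\begin{claim}
If $0\leq t\leq R$ and $20\eta R\leq\ell\leq R$, then $(t,\ell)$ has exponent $\kappa/15$.
\end{claim}

\begin{subproof}
Let $\TT=\{(S,E'):z(S,E')\in X_{\tau^4}\}$, which is allowed by Claim \ref{claimcusp}, and let $k=\lfloor\ell/4\rfloor$. Suppose that $S_1$ and $S_2$ agree after their first $k$ letters, and that the lattices $L_j=z(S_j,E')$ lie in $X_{\tau^4}\cap B_{b^{-\ell}}z'$. Then $L_2=\gamma L_1$ with $\|\gamma-I\|\ll b^{-\ell}$. Up to a common scaling, $L_1$ and $L_2$ have index $b^k$ in one lattice, so $L_2\subset b^{-k}L_1$.

The lattice $L_1$ has a basis of vectors $v$ of length $O(\tau^{-4})$. For these, $\gamma v-v$ belongs to $b^{-k}L_1$ and has length $O(b^{-\ell}\tau^{-4})$, which is less than $b^{-k}\tau^4$. Hence $\gamma=I$, and so $S_1=S_2$. By (i), the ball has mass at most $b^{-\kappa k}\leq b^{-\kappa\ell/5}$.
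\end{subproof}

For $0\leq j\leq J$ let $\mathcal P_j$ be the set of $(t,\ell)$ with
\[
(1-2^{-j})R/2\leq t\leq R,\qquad 20\eta\epsilon^{-j}R\leq\ell\leq2^{-j-1}R.
\]

\begin{claim}
Let $j<J$. If every element of $\mathcal P_j$ has exponent $s\in[\kappa/15,1-\kappa']$, then every element of $\mathcal P_{j+1}$ has exponent $s+\epsilon/2$.
\end{claim}

\begin{subproof}
Let $(t,\ell)\in\mathcal P_{j+1}$. Then $(t-\ell,\ell')\in\mathcal P_j$ for $\epsilon\ell\leq\ell'\leq2\ell$. Let $\TT$ be the intersection of the corresponding sets, of which there are at most $R$. Fix $E'\in\Sigma^{t-\ell}$ with $Q_0(E'*)>0$, and put
\begin{equation}\label{nuzeta}
\nu=\sum_{S:(S,E')\in\TT}P(S)\,\delta_{z(S,E')},\qquad
\zeta(0.E'')=\frac{Q(E'E''*)}{Q_0(E'*)}\quad(E''\in\Sigma^\ell).
\end{equation}
The measure $\nu$ satisfies the hypothesis of Lemma \ref{lemgain} with $s-\epsilon/2$ in place of $s$. An interval of length $r\in[b^{-2\ell},b^{-2\epsilon\ell}]$ allows at most two choices for the first $\lfloor\frac12\log_b(1/r)\rfloor$ digits, so by (iii) its $\zeta$-mass is at most $r^{\kappa/3}$.

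Since $z(S,E'E'')=a(\ell)u(0.E'')z(S,E')$, the lemma gives the required bound. Summing the exceptional masses with the weights $Q_0(E'*)$ shows that the discarded pairs are negligible. Finally we discard those excluded by Claim \ref{claimcusp}.
\end{subproof}

It follows that every element of $\mathcal P_J$ has exponent $1-\kappa'$. We use this for $(R-k,2k)$, where $k=\lfloor2^{-J-2}R\rfloor$. Fix $E'\in\Sigma^{R-k}$ and define $\nu$ and $\zeta$ as in \eqref{nuzeta}, but with $E''\in\Sigma^k$ and with the atoms of $\nu$ at $g_{SME'}\Gamma(b^m)$. Let $\tilde\nu$ be the average of the translates of $\nu$ by $B_{b^{-2k}}$. This ball injects at points of $X_{\tau^4}$, and the cover has degree at most $b^{3m}$. So $\tilde\nu$ has density $O(b^{3m+6\kappa'k})$.

Assume $\sup F=1$, and let $F_1$ be the average of $F$ against a smooth bump function on $B_{r/2}$. Then $\int F_1=\int F$ and $\|F_1\|_{C^1}\ll r^{-1}$. If $c$ is small, then $g_{E''}B_{b^{-2k}}g_{E''}^{-1}\subset B_{r/2}$. Therefore
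\[
\sum_{E''}\zeta(0.E'')\int\inf_{B_rg_{E''}z}F\,d\nu(z)\leq|P||\zeta|\int F+\int F_2\,d\tilde\nu,
\]
where $F_2=\sum_{E''}\zeta(0.E'')\,(F_1-\int F)\circ g_{E''}$.

Expand $\|F_2\|_2^2$, using $g_vg_w^{-1}=u(b^k(0.v-0.w))$. By (iii), the pairs with $|0.v-0.w|\leq b^{-k/2}$ have mass $O(b^{-\kappa k/2})$. By \eqref{decay}, the others contribute $O(r^{-2}b^{-k/8})$. Thus
\[
\Big|\int F_2\,d\tilde\nu\Big|\ll b^{3m+6\kappa'k}\,r^{-1}b^{-\kappa k/4}\leq b^{4cR-\kappa k/6}.
\]
Sum over $E'$ with the weights $Q_0(E'*)$, add the negligible set, and take $c$ small. \qed

\section{An inequality for stationary digits}\label{secstationary}

\subsection{Chains of Hecke neighbours}
Fix a word $w$ of length $m$, and let $w^i$ be its suffix of length $i$. For $z=g\Gamma(b^m)$ and $0\leq i\leq m$ put $L_i(z)=g\,g_{w^i}\Z^2$. This is well defined, since $\Gamma(b^m)$ preserves every lattice between $b^m\Z^2$ and $\Z^2$. The next lemma is a Chernoff bound for expander walks; compare \cite{Gillman}.

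\begin{lemma}\label{lemhecke}
There is $0<\lambda_0\leq1/10$, depending only on $b$, such that all Borel functions $\Phi_i:X\to[-1,1]$ satisfy
\[
\int\exp\Big(\lambda_0\sum_{i=0}^{m-1}\Big[\Phi_i(L_i(z))-\int\Phi_i-\int\Phi_i^2\Big]\Big)\,dz\leq1.
\]
\end{lemma}

\begin{proof}
Call $(L_0,\ldots,L_j)\in X^{j+1}$ a \emph{chain} if the lattices $b^{i/2}L_i$ decrease and the last has cyclic quotient in the first. By the theory of elementary divisors, the chains form the single $G$-orbit of $(a(i)\Z^2)_{0\leq i\leq j}$. So $(L_i(z))_i$ is distributed according to the unique invariant probability measure on chains.

A sequence is a chain as soon as any three consecutive terms are. Indeed, at each prime dividing $b$ the condition says that a path in the Bruhat--Tits tree does not backtrack. Extending a random chain one uniform step at a time therefore produces the invariant measure. Hence the pairs $(L_i,L_{i+1})$ form a stationary Markov chain on $G/\Gamma'$, where $\Gamma'=\SL_2(\Z)\cap a(1)\SL_2(\Z)a(-1)$.

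For even $l$, the $l$-step transition operator $\mathcal A$ is the normalized Hecke operator of $a(l)\in\SL_2(\mathbb Q)$ for the congruence group $\Gamma'$. Its norm on $L^2$ functions of mean zero tends to $0$ as $l\to\infty$ \cite[Theorem 1.1]{COU}. Fix $l$ so that this norm is at most $1/10$.

Let $\phi$ satisfy $|\phi|\leq1$, $\int\phi=0$ and $\|\phi\|_2=s$. Write a unit vector of $L^2$ as $p+\phi_0$, with $p$ constant, $\int\phi_0=0$ and $\|\phi_0\|_2=q$. The function $(1+\phi)(p+\phi_0)$ has mean at most $|p|+sq$ in absolute value, and lies within $s+2q$ of a constant. So its image under $\mathcal A$ has squared norm at most
\[
(|p|+sq)^2+(s+2q)^2/100\leq1+4s^2.
\]
Thus multiplication by $1+\phi$ followed by $\mathcal A$ has norm at most $e^{2s^2}$.

Now let $v=\int\Phi_i^2$ and $W=\exp((\Phi_i-\int\Phi_i)/10)$. Then $1\leq\int W\leq e^{v/100}$, and $\phi=W/\int W-1$ satisfies $|\phi|\leq1$ and $s^2\leq4v/100$. So multiplication by $We^{-v/10}$ followed by $\mathcal A$ is a contraction. This proves the inequality, with $1/10$ in place of $\lambda_0$, for the sum over one residue class modulo $l$. H\"older's inequality gives the lemma with $\lambda_0=1/(10l)$.
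\end{proof}

\subsection{The window inequality}\label{subwindow}
Let $(x_t)_{t\in\Z}$ be the two-sided stationary digit process of $\mu$, with law $\PP$ and left shift $T$, and let $\xi=0.x_1x_2\cdots$. Let $h>0$ be its entropy. Put $\kappa=h/(4\log b)$, take $\eta$ and $c$ from Proposition \ref{propblocks}, and fix a power of two $K\geq\max(17/c,4/\eta,4)$.

Let $0<\beta<1/2$ be so small that $-\beta\log\beta-(1-\beta)\log(1-\beta)\leq h/4$. The function $\iota=-\log\PP(x_0\mid x_{<0})$ has mean $h$. By the theorems of Birkhoff and Egorov, there is a set $\mathcal G$, depending only on $x_{\leq0}$, with $\PP(\mathcal G)\geq1-\beta$, on which $\frac1k\sum_{j=0}^{k-1}\iota\circ T^{-j}\to h$ uniformly. Put
\[
\chi_t=1_{\mathcal G}\circ T^t,\qquad\hat x_t=(x_t,\chi_t),\qquad h_j=H(\hat x_0\mid\hat x_{(0,j]}),
\]
and let $\FF_t$ be the $\sigma$-algebra generated by $\hat x_{(0,t]}$. The process $\hat x$ is ergodic with entropy $h$, and the conditional entropies $h_j$ decrease.

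Given $m$, put $R=Km$ and $r_m=b^{-2m}$. For $n\geq4R$ write
\[
S=x_{(0,R]},\qquad M=x_{(R,n-R]},\qquad\hat M=\hat x_{(R,n-R]},\qquad E=x_{(n-R,n]}.
\]
Let $P_0$ and $Q_0$ be the conditional laws of $S$ and $E$ given $\hat M$. Let $\WW$ be the event that $S$ and $E$ satisfy (i)--(iii) of Proposition \ref{propblocks}. Define
\[
\omega_{n,m}=\frac1m\sum_{i=0}^{m-1}1_\WW\circ T^i,\qquad\delta_{n,m}=h_{n-2R}-h_{n+2R}+e^{-m}.
\]
The weight $\omega_{n,m}$ takes values in $[0,1]$ and is $\FF_{n+m}$-measurable.

\begin{proposition}\label{propwindow}
Let $m$ be large, and let $U$ be an $\FF_{n-R}$-measurable variable with values in $\{-1,0,1\}$. Let $\Phi:X\to[-1,1]$ be a Borel function chosen according to the values of $U$ and $\hat x_{(n,n+m]}$. Then
\[
\EE\Big[\omega_{n,m}\Big(\inf_{B_{r_m}\Lambda_n}\Phi-\int\Phi-\int\Phi^2\Big)\Big]\leq C\delta_{n,m},
\]
where $C$ depends only on $b$ and $h$.
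\end{proposition}

\begin{proof}
Let $Y$ be the expression in round brackets. By stationarity, the left side equals $\frac1m\EE[1_\WW\sum_{i=0}^{m-1}Y\circ T^{-i}]$.

Let $\Phi_i$ be the function chosen at the point $T^{-i}x$. Form the lattices $L_i$ from the word $x_{(-m,0]}$, and put $z_0=g_{SME}\Gamma(b^m)$. With $y=0.x_{n+1}x_{n+2}\cdots$ we have
\[
\Lambda_n\circ T^{-i}=a(-i)u(y)L_i(z_0).
\]
Let $y'=0.x_{(n,n+4m]}$, and define
\[
F(z)=\exp\Big(\lambda_0\sum_{i=0}^{m-1}\Big[\Phi_i\big(a(-i)u(y')L_i(z)\big)-\int\Phi_i-\int\Phi_i^2\Big]\Big).
\]
Then $F\leq e^m$, and $\int F\leq1$ by Lemma \ref{lemhecke}. Let $r=b^{-cR}\leq b^{-4m}$. For $z\in B_rz_0$, the point $a(-i)u(y')L_i(z)$ lies within $O(b^{-3m})$, hence within $r_m$, of $\Lambda_n\circ T^{-i}$. Let $\Theta$ equal $\inf_{B_rz_0}F$ on $\WW$ and $1$ elsewhere. Then $\Theta$ is a function of $\hat x_{(-m,n+4m]}$, and
\begin{equation}\label{theta}
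\lambda_01_\WW\sum_{i=0}^{m-1}Y\circ T^{-i}\leq\log\Theta.
\end{equation}

Let $\PP'$ be the law obtained by sampling $\hat M$, and then sampling $\hat x_{(-m,R]}$ and $\hat x_{(n-R,n+4m]}$ independently from their conditional laws given $\hat M$.

\begin{claim}
$\EE'\Theta\leq1+e^{-m}$.
\end{claim}

\begin{subproof}
Fix $\hat M$. The function $F$ is determined by the data
\[
\mathsf p=\big(x_{(-m,0]},(U\circ T^{-i})_{0\leq i<m}\big),\qquad\mathsf q=\hat x_{(n-m,n+4m]},
\]
which take at most $(3b)^m(2b)^{5m}\leq b^{13m}$ values. Under $\PP'$, the pairs $(\mathsf p,S)$ and $(\mathsf q,E)$ are independent given $\hat M$.

Fix $\mathsf p$ and $\mathsf q$. Let $P(S)=\PP(\mathsf p,S\mid\hat M)$ if $S$ satisfies (i) and (ii), and let $Q(E)=\PP(\mathsf q,E\mid\hat M)$ if $E$ satisfies (iii). Let both vanish otherwise. Apply Proposition \ref{propblocks} and sum over $\mathsf p$ and $\mathsf q$. The products $|P||Q|$ add up to $\PP'(\WW\mid\hat M)$, so
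\[
\EE'[1_\WW\Theta\mid\hat M]\leq\PP'(\WW\mid\hat M)+b^{13m}e^mb^{-17m}.
\]
Since $\Theta=1$ off $\WW$, the claim follows.
\end{subproof}

The relative entropy of the true law of $\hat x_{(-m,n+4m]}$ with respect to $\PP'$ is the mutual information of the two outer blocks given $\hat M$. By the chain rule it equals
\[
I=\sum_{-m<j\leq R}(h_{n-R-j}-h_{n+4m-j})\leq2R\,(h_{n-2R}-h_{n+2R}).
\]
Jensen's inequality gives $\EE\log\Theta\leq I+\log\EE'\Theta$. Combine this with \eqref{theta}, divide by $\lambda_0m$, and recall that $R/m=K$.
\end{proof}

\subsection{The weights}
From now on $N$ runs over large powers of two. Let $m_1$ and $m_2$ be powers of two within a factor $2$ of $N^{1/20}$ and $N^{1/5}$, and let $m_3=N/(4K)$. For $m\in\{m_1,m_2,m_3\}$ put $\NN(m)=m\Z\cap[N,2N)$. The \emph{windows} $(n,n+m]$, $n\in\NN(m)$, partition $(N,2N]$. Since $h_j$ decreases,
\begin{equation}\label{budget}
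\sum_N\sum_{n\in\NN(m)}\delta_{n,m}\ll\sum_N\big(h_{N/2}-h_{4N}+Ne^{-m}\big)<\infty.
\end{equation}

\begin{lemma}\label{lemweights}
Almost surely, the following holds for large $N$, all $m\in\{m_1,m_2,m_3\}$ and all $n\in\NN(m)$. If $\chi_t=1$ for some $t\in(n,n+m]$, and $\Lambda_{t'}\in X_{b^{-\eta R/2}}$ for all integers $0\leq t'\leq3N$, then $\omega_{n,m}=1$.
\end{lemma}

\begin{proof}
We use the following observation, as in \cite{AC}. If $w$ is a random word and $p$ is a $\mathcal B$-measurable probability vector, then $\EE[p(w)/\PP(w\mid\mathcal B)]\leq1$. Hence
\begin{equation}\label{ratio}
p(w)\leq N^{10}\,\PP(w\mid\mathcal B)
\end{equation}
except with probability $N^{-10}$. We need $O(N^4)$ instances for each $N$, so almost surely they all hold for large $N$. Note that $N^{10}=e^{o(R)}$. Fix $0\leq i<m$. We check (i)--(iii) for $T^ix$.

(i) Let $I=(i,i+k]$ with $\eta R\leq k\leq R$, and let $\mathcal B$ be generated by $\hat x_{>i+k}$. By the ergodic theorem, $\PP(\hat x_I\mid\mathcal B)=e^{-hk+o(R)}$. Apply \eqref{ratio} to the word $\chi_I$, with $p$ the Bernoulli measure giving the letter $0$ probability $\beta$. By the ergodic theorem and the choice of $\beta$, this gives $\PP(\chi_I\mid x_I,\mathcal B)\geq e^{-hk/4-o(R)}$. So $\PP(x_I\mid\mathcal B)\leq e^{-3hk/4+o(R)}$. The ratio in (i) is the probability of $x_I$ given a sub-$\sigma$-algebra of $\mathcal B$. By \eqref{ratio} it is at most $e^{-hk/4}=b^{-\kappa k}$.

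(ii) Let $t'=n+i-R$. For some $y\in[0,1]$, the lattice $\Lambda_{t'}$ contains $b^{i/2}u(y)g_{x_{(i,t']}}\Z^2$. Since $i\leq\eta R/4$, condition (ii) follows from the hypothesis.

(iii) Let $(j,j']\subset(n+i-R,n+i]$ have length at least $\eta R$. Each $\chi_l$ is a function of $x_{\leq l}$. So by \eqref{ratio}, the ratio in (iii) is at most
\[
N^{10}\,\PP(x_{(j,j']}\mid x_{\leq j})=N^{10}\exp\Big(-\sum_{j<l\leq j'}\iota\circ T^l\Big).
\]
Drop the terms with $l>t$, which are nonnegative and number at most $m\leq(j'-j)/4$. Since $T^tx\in\mathcal G$, the remaining sum is at least $\frac34h(j'-j)-o(R)$. This gives (iii).
\end{proof}

\section{Proof of Theorem \ref{thmflow}}\label{secproof}

We may assume that $\int f=0$ and $|f|\leq1$. We treat separately the times with $\chi_t=0$ and those with $\chi_t=1$. Since $c_f$ is summable, any weights $e_t\in\{0,1\}$ satisfy
\begin{equation}\label{variance}
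\int\Big(\sum_te_t\,f\circ a(t)\Big)^2\ll\sum_te_t.
\end{equation}
Let $\rho$ be a fixed negative power of $N$ for which $\int\osc_\rho f\leq N^{-5}$, and put
\[
\mathcal O_m(z)=\sum_{t=1}^m\osc_\rho f(a(t)z).
\]
For $t\in(N,2N]$ let $f_t=f\big(a(t)u(0.x_{(0,t+m_1]})\Z^2\big)$. This is an $\FF_{t+m_1}$-measurable substitute for $f(\Lambda_t)$. For large $N$, each of our three values of $m$, and $n\in\NN(m)$,
\begin{equation}\label{approx}
\sum_{t=1}^m|f_{n+t}-f(a(t)z)|\leq\mathcal O_m(z)\qquad\text{for all }z\in B_{r_m}\Lambda_n.
\end{equation}

\subsection{Long windows}
We start with an estimate for Haar measure.

\begin{lemma}\label{lemhaar}
There is $C_1=C_1(b,f)$ such that for large $N$ and all $e_1,\ldots,e_N\in\{0,1\}$ with $\sum e_t\leq2\beta N$,
\[
\vol\Big\{z:\max_{k\leq N}\Big|\sum_{t=1}^ke_tf(a(t)z)\Big|>C_1\sqrt\beta\,\varphi(N)\Big\}\ll(\log N)^{-2}.
\]
\end{lemma}

\begin{proof}
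We may replace $f$ by its smoothing $\tilde f$ at scale $\rho$, since $\|f-\tilde f\|_1\leq N^{-5}$. Let $l=m_1$ and $\Psi_j=\sum_{t=1}^le_{jl+t}\,\tilde f\circ a(t)$. Both $\Psi_j$ and $\Psi_j^2$ have $C^1$ norm at most $b^{2l}$.

Let $z$ be Haar distributed and let $y\in[0,1]$ be uniform and independent of $z$. Then $u(y)z$ is Haar distributed. Put $Z_j=\Psi_j(a(jl)u(y)z)$, and let $\mathcal H_j$ be generated by $z$ and the first $jl$ digits of $y$. The variable $Z_j$ is within $O(b^{-l})$ of an $\mathcal H_{j+3}$-measurable one. By \eqref{decay},
\[
\Big\|\int_0^1\phi(a(k)u(s)\,\cdot\,)\,ds-\int\phi\Big\|_2\ll b^{-k/8}\|\phi\|_{C^1}.
\]
Taking $k=40l$, we see that for $j\geq40$ both $\EE[Z_j\mid\mathcal H_{j-40}]$ and $\EE[Z_j^2\mid\mathcal H_{j-40}]-\int\Psi_j^2$ have $L^2$ norm $O(b^{-3l})$.

So outside an event of probability $O(b^{-l/2})$, the partial sums of the $Z_j$ along each residue class modulo $43$ are within $O(l)$ of a martingale. Its increments are $O(l)$, and by \eqref{variance} its predictable variation is $O(\beta N)$ outside the same event. Freedman's inequality \cite{Freedman} bounds the probability that such a martingale ever exceeds $s$ in absolute value by $2\exp(-s^2/O(\beta N+ls))$. Take $s$ to be a large multiple of $\sqrt\beta\,\varphi(N)$.
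\end{proof}

\begin{lemma}\label{lemlong}
Almost surely, for all large $n$ we have $\Lambda_n\in X_{1/n}$ and
\[
\sum_{t\leq n}|f(\Lambda_t)-f_t|\ll\log n,\qquad
\Big|\sum_{t\leq n}(1-\chi_t)f(\Lambda_t)\Big|\ll\sqrt\beta\,\varphi(n).
\]
\end{lemma}

\begin{proof}
The measure $\mu$ is exact dimensional of dimension $h/\log b>0$. By \cite[Theorems 1.4 and 1.5]{DFSU}, such a measure on the line is extremal: almost surely $\inf_{p,q}q^{1+\epsilon}|q\xi-p|>0$ for every $\epsilon>0$. It follows that the shortest vector of $\Lambda_t$ has length $b^{-o(t)}$.

Let $m=m_3$, so that $R=N/4$. By the ergodic theorem, for large $N$ every window contains a time with $\chi_t=1$, and at most $2\beta N$ times with $\chi_t=0$. So by Lemma \ref{lemweights}, almost surely $\omega_{n,m}=1$ for all large $N$ and $n\in\NN(m)$.

Given $n\in\NN(m)$, put $e_t=1-\chi_{n+t}$ for $1\leq t\leq m$. Let $\Omega_n$ be the set of $z$ satisfying at least one of the following:
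\begin{itemize}
\item $a(t)z\notin X_{1/N}$ for some integer $1\leq t\leq m$;
\item $\sum_{t=1}^m\osc_{\rho/2}f(a(t)z)>1$;
\item $\sum e_t\leq2\beta N$ and $\max_{k\leq m}|\sum_{t=1}^ke_tf(a(t)z)|>C_1\sqrt\beta\,\varphi(N)+1$.
\end{itemize}
We have $\vol(X\setminus X_{2/N})\ll N^{-2}$ and $\vol\{\mathcal O_m>1\}\leq N^{-4}$. Together with Lemma \ref{lemhaar}, this gives $\vol(B_{r_m}\Omega_n)\ll(\log N)^{-2}$. Proposition \ref{propwindow}, applied to the indicator function of $B_{r_m}\Omega_n$, yields
\[
\EE[\omega_{n,m}1_{\Omega_n}(\Lambda_n)]\ll(\log N)^{-2}+\delta_{n,m}.
\]
There are $4K$ windows for each $N$, so by \eqref{budget} these bounds are summable. Thus almost surely $\Lambda_n\notin\Omega_n$ for all but finitely many windows. Summing over windows gives the three assertions.
\end{proof}

In particular, the second hypothesis of Lemma \ref{lemweights} also holds for $m_1$ and $m_2$. So almost surely, for large $N$ and these values of $m$,
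\begin{equation}\label{one}
\omega_{n,m}=1\quad\text{unless $\chi$ vanishes on }(n,n+m].
\end{equation}

\subsection{Short windows}

\begin{lemma}\label{lemdrift}
Let $m$ be $m_1$ or $m_2$, and let $A\leq\sqrt N/3$ and $V$ be positive numbers depending on $N$. For $n\in\NN(m)$ let $Y_n$ be a random variable with $|Y_n|\leq A$. Suppose that there are Borel functions $\Psi$ and $\mathcal E\geq0$ on $X$, chosen according to $n$ and $\hat x_{(n,n+m]}$, such that
\[
|\Psi|\leq A,\quad\int\Psi=0,\quad\int\Psi^2\leq V,\quad\int\mathcal E\leq N^{-2},\quad|Y_n-\Psi|\leq\mathcal E\text{ on }B_{r_m}\Lambda_n.
\]
Put $d_n=\EE[\omega_{n,m}Y_n\mid\FF_{n-R}]$. Then almost surely, for large $N$,
\[
\sum_{n\in\NN(m)}|d_n|\leq(1+2V/m)\sqrt N.
\]
\end{lemma}

\begin{proof}
Let $\lambda=N^{-1/2}$. Let $U$ be the sign of $d_n$ if $|d_n|>2\lambda V$, and $0$ otherwise. Put $\Phi=\lambda U\Psi+\lambda\min(\mathcal E,2A)$. Then $|\Phi|\leq1$, and
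\[
\inf_{B_{r_m}\Lambda_n}\Phi\geq\lambda UY_n,\qquad\int\Phi+\int\Phi^2\leq2\lambda^2V|U|+O(N^{-2}).
\]
Proposition \ref{propwindow} gives
\[
\lambda\,\EE(|d_n|-2\lambda V)_+=\lambda\,\EE[\omega_{n,m}UY_n]-2\lambda^2V\,\EE|U|\ll\delta_{n,m}+N^{-2}.
\]
By \eqref{budget}, the right side is summable over all $N$ and $n\in\NN(m)$. So almost surely $\lambda\sum_n(|d_n|-2\lambda V)_+\leq1$ for large $N$. Since there are $N/m$ windows, the lemma follows.
\end{proof}

Write
\[
G_{n,m}=\sum_{t=1}^m\chi_{n+t}f_{n+t},\qquad\Psi_{n,m}=\sum_{t=1}^m\chi_{n+t}\,f\circ a(t).
\]
The variable $G_{n,m}$ is $\FF_{n+2m}$-measurable. Both $G_{n,m}$ and $\Psi_{n,m}$ vanish in the exceptional case of \eqref{one}.

\medskip
\noindent{\bf The martingale.}
Apply Lemma \ref{lemdrift} with $m=m_1$, $Y_n=G_{n,m}$, $\Psi=\Psi_{n,m}$, $\mathcal E=\mathcal O_m$ and $A=m$. The hypotheses hold with $V\ll m$, by \eqref{variance} and \eqref{approx}. So almost surely, for large $N$,
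\begin{equation}\label{drift}
\sum_{n\in\NN(m_1)}|d_n|\ll\sqrt N.
\end{equation}
The variable $\Delta_n=\omega_{n,m_1}G_{n,m_1}-d_n$ is bounded by $2m_1$, is $\FF_{n+2m_1}$-measurable, and has conditional mean zero given $\FF_{n-Km_1}$. Define
\[
\MM_t=\sum_N\sum_{n\in\NN(m_1)}\EE[\Delta_n\mid\FF_t].
\]
For each $t$ only finitely many terms are nonzero, and $(\MM_t)$ is a martingale. It differs from $\sum_{n<t}\Delta_n$ in only $O(K)$ terms, so
\begin{equation}\label{mart}
\MM_t=\sum_{n<t}\Delta_n+O(t^{1/20}).
\end{equation}
By \eqref{one}, \eqref{drift} and Lemma \ref{lemlong}, almost surely for large $t$,
\begin{equation}\label{martapprox}
\sum_{s\leq t}\chi_sf(\Lambda_s)=\MM_t+O(\sqrt t).
\end{equation}

\medskip
\noindent{\bf Its quadratic variation.}
Now let $m=m_2$ and $v_n=\int\Psi_{n,m}^2\ll m$. Apply Lemma \ref{lemdrift} with
\[
Y_n=G_{n,m}^2-v_n,\qquad\Psi=\Psi_{n,m}^2-v_n,\qquad\mathcal E=2m\mathcal O_m,\qquad A=m^2,\qquad V\ll m^3.
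\]
The conditional means $d'_n$ satisfy $\sum_{n\in\NN(m)}|d'_n|\ll m^2\sqrt N\ll N^{9/10}$. The variables $\omega_{n,m}Y_n-d_n'$ split into $K+2$ sequences of martingale differences bounded by $2m^2$. By Azuma's inequality and the Borel--Cantelli lemma, their partial sums are almost surely $O(N^{19/20})$. In view of \eqref{one}, all partial sums of $G_{n,m}^2-v_n$ over $\NN(m)$ are $o(N)$.

Let $n_1<n_2<\cdots$ enumerate the union over $N$ of the sets $\NN(m_2)$. We have $v_n=\sum_{t,t'}\chi_t\chi_{t'}c_f(t-t')$, the sum being over $t$ and $t'$ in the window. By the ergodic theorem and the summability of $c_f$,
\[
\sum_{j<J}v_{n_j}=\sigma_\beta^2n_J+o(n_J),\qquad\text{where}\quad
\sigma_\beta^2=\sum_kc_f(k)\,\EE[\chi_0\chi_k]=\sigma(f)^2+O(\beta).
\]

Let $\Xi_j=\MM_{n_{j+1}}-\MM_{n_j}$. By \eqref{mart}, $|\Xi_j|\ll n_j^{1/5}$ everywhere. Almost surely, for large $j$, the difference $\Xi_j-G_{n_j,m_2}$ is bounded by $O(m_1)$ plus the sum of the $|d_n|$ over the window, and that sum is at most $m_2$. So by \eqref{drift},
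\[
\sum_{n_j\in\NN(m_2)}(\Xi_j-G_{n_j,m_2})^2\ll Nm_1^2/m_2+m_2\sqrt N=o(N).
\]
Combining these estimates by the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{qv}
\sum_{j<J}\Xi_j^2=\sigma_\beta^2n_J+o(n_J)\qquad\text{almost surely.}
\end{equation}

\subsection{Completion of the proof}
We use the Skorokhod embedding for martingales \cite[Theorem A.1]{HH}. It provides a Brownian motion $\mathbf B$ and times $\tau_j\geq0$ such that, without changing the law of $(\Xi_j)$, we have $\sum_{j<J}\Xi_j=\mathbf B(\sum_{j<J}\tau_j)$. Moreover, the variables $\tau_j-\Xi_j^2$ are martingale differences, and $\EE\tau_j^2\ll\EE\,\Xi_j^4\ll n_j^{4/5}$.

Since $\sum_jn_j^{-6/5}<\infty$, the strong law for martingales and \eqref{qv} give $\sum_{j<J}\tau_j=\sigma_\beta^2n_J+o(n_J)$. By Strassen's theorem for Brownian motion \cite{Strassen}, a time change of size $o(t)$ alters $\mathbf B$ by $o(\varphi(t))$. Between consecutive times $n_j$, the martingale moves by $O(t^{1/5})$. Hence
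\[
\MM_t=\mathbf B(\sigma_\beta^2t)+o(\varphi(t)).
\]
By Strassen's theorem again, the rescaled paths of $\MM$ are almost surely relatively compact, with limit set $\sigma_\beta\mathcal K$.

Finally, \eqref{martapprox} and Lemma \ref{lemlong} show that almost surely
\[
\limsup_{n\to\infty}\frac{1}{\varphi(n)}\max_{t\leq n}|\Sum_tf-\MM_t|\ll\sqrt\beta,
\]
with an implied constant independent of $\beta$. Let $\beta\to0$ along a sequence. Since $\sigma_\beta\to\sigma(f)$ and $\mathcal K$ is compact, the rescaled paths of $\Sum f$ are relatively compact, with limit set $\sigma(f)\mathcal K$. The last assertion of Theorem \ref{thmflow} is contained in Lemma \ref{lemlong}. This proves Theorem \ref{thmflow}, and with it Theorem \ref{thmCF}. \qed

\end{document}
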